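\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tf}{\mathrm F}
\newcommand{\eps}{\varepsilon}
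\newcommand{\ind}{\mathbf 1}
\newcommand{\out}{\operatorname{out}}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Directed polymers of finite length]{The tail of the partition function for directed polymers of finite length in weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed polymer in a random environment on $\Z^d$, $d\ge3$, anywhere in the weak disorder phase. Junk and Lacoin proved that the limit of the normalized partition function $W_n$ has a tail of order $u^{-p}$, with $p\ge 1+\frac2d$. We determine $\P(W_n>u)$ up to an error $o(u^{-p})$, uniformly in the length $n\le\infty$. It equals $Cu^{-p}$ times a profile which is Gaussian when $p\ge1+\frac6d$ and stable when $1+\frac2d<p<1+\frac6d$. At the critical temperature the profile is $\exp(-\frac{4\log u}{d\log n})$, whatever the law of the environment. The running maxima of the point-to-line and point-to-point partition functions have the same profile. We deduce an asymptotic equivalent for $\E[W_n^p]$ in the whole phase. In particular this moment grows like a multiple of $\log n$ at criticality, as conjectured by Junk and Lacoin.
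\end{abstract}

\maketitle

\section{Introduction}

The directed polymer in a random environment is a simple random walk on $\Z^d$ whose paths are reweighted by an i.i.d.\ space-time field; see \cite{Zy24} for a survey. Its normalized partition function $W_n$ is a positive martingale \cite{B89}. When $d\ge3$, the limit $W_\infty$ is positive up to and including a critical inverse temperature $\beta_c$ \cite{CY06,JL24b,JL25}. This range of temperatures is the weak disorder phase.

\medskip

Junk and Lacoin \cite{JL24a} proved that in this phase $\P(W_\infty>u)$ lies between two multiples of $u^{-p}$, where $p=p^*(\beta)$ is the threshold for boundedness of moments. Their theorem concerns a polymer of infinite length, and it raises two questions.
\begin{itemize}
\item[(A)] How long must the polymer be for the power tail to appear at height $u$, and what is $\P(W_n>u)$ at that length?
\item[(B)] Does the answer single out the critical point?
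\end{itemize}
The closest results are those of \cite{JL26b} on the moment $\E[W_n^p]$, which is an integral of the tail. Its order of growth is found there for $p\notin\{1+\frac2d,1+\frac4d\}$. At $\beta_c$, where $p=1+\frac2d$, it is shown to lie between $c\log n/\log\log n$ and $e^{C(\log\log n)^2}$.

\medskip

We answer both questions by proving that
\[
\P(W_n>u)=\big(C\,\Phi(n,\log u)+o(1)\big)u^{-p}
\]
uniformly in $n$, and by identifying $\Phi$. Below $\beta_c$, the length needed to reach height $u$ is polylogarithmic in $u$ and has stable or Gaussian fluctuations. At $\beta_c$ it is a random power of $u$, and the law of that power depends only on the dimension.

\medskip

The main work is to find how the growth rate of $\E[W_n^q]$ vanishes as $q\downarrow p$. We construct eigenfunctions for the evolution of the point-to-point partition function and compare two values of $q$ through an exact identity. At $\beta_c$ this identity yields a differential inequality which is rigid enough to determine the answer.

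\section{Model and results}

\subsection{Definitions and previous results}

Let $(X_k)$ be the simple random walk on $\Z^d$, $d\ge3$, started from $0$, with law $P$. Let $(\omega_{k,x})_{k\ge1,x\in\Z^d}$ be non-constant i.i.d.\ variables with law $\P$, such that $\lambda(\beta):=\log\E[e^{\beta\omega_{1,0}}]$ is finite for all real $\beta$. Let $\cF_n=\sigma(\omega_{k,x}:k\le n)$. We fix $\beta>0$ and set $\xi_{k,x}=e^{\beta\omega_{k,x}-\lambda(\beta)}$,
\[
\hat W_n(x)=E\Big[\prod_{k=1}^n\xi_{k,X_k}\ind_{\{X_n=x\}}\Big],\qquad W_n=\sum_x\hat W_n(x),
\]
\[
W^*_n=\sup_{k\le n}W_k,\qquad \hat W_n^*=\sup_{k\le n,\,x\in\Z^d}\hat W_k(x).
\]
\emph{Throughout the paper we assume weak disorder}, that is, $W_\infty>0$ a.s. Define
\[
p=\sup\Big\{q\ge1:\sup_n\E[W_n^q]<\infty\Big\},\qquad \tf(q)=\lim_{n\to\infty}\frac1n\log\E[W_n^q]\quad(q\ge1).
\]
The function $\tf$ is convex and vanishes on $[1,p]$. By submultiplicativity, $\E[W_n^q]\ge e^{n\tf(q)}$.

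\begin{thmx}[{\cite[Theorem 2.1, Corollaries 2.8 and 2.11, Lemma 4.8]{JL24a}}]\label{thA}
\leavevmode
\begin{itemize}
\item[(i)] We have $p\in[1+\frac2d,\infty)$, and $\tf(q)>0$ for $q>p$.
\item[(ii)] The tails of $W_\infty$, $W^*_\infty$ and $\hat W^*_\infty$ at height $u$ are of order $u^{-p}$ as $u\to\infty$.
\item[(iii)] Start the walk from a probability distribution $\mu$. The probability that the partition function ever reaches $2$ tends to $0$ as $\max_x\mu(x)\to0$, uniformly in $\mu$.
\end{itemize}
\end{thmx}

We also use delocalization \cite[Theorem 2.1]{CSY03}, the central limit theorem \cite{CY06}, and the local limit theorem \cite[Theorem 1 and Corollary 3]{JL26a}, which extends \cite{J23}.

\begin{thmx}[\cite{CSY03,CY06,JL26a}]\label{thB}
\leavevmode
\begin{itemize}
\item[(i)] Almost surely $\max_x\hat W_n(x)\to0$. The measure $\hat W_n/W_n$, rescaled by $\sqrt n$, converges in probability to the Gaussian limit of the simple random walk.
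\item[(ii)] For $1<a<p$ we have $\E[\hat W_n(x)^a]\le C_an^{-da/2}e^{-|x|^2/(C_an)}$.
\item[(iii)] If $m=m_n\to\infty$ and $2m\le n$, then
\[
\sup_x\E\big|\hat W_n(x)-W_m\,P(X_n=x)\,\overleftarrow W_m(n,x)\big|=o(n^{-d/2}),
\]
where $\overleftarrow W_m(n,x)=E[\prod_{k=0}^{m-1}\xi_{n-k,x-X_k}]$.
\end{itemize}
\end{thmx}

Our results are expressed through the number $\kappa\ge0$ and the function $\psi:[0,\infty)\to[0,\infty)$ given by
\[
\kappa=\frac d2(p-1)-1,\qquad \tf\big(p+\psi(s)\big)=s .
\]
By Theorem~\ref{thA}(i), $\psi$ is continuous, concave and strictly increasing, with $\psi(0)=0$. When $\beta_c<\infty$, the case $\kappa=0$ is exactly the case $\beta=\beta_c$ (\cite[Corollary 2.5]{JL25} and \cite[Proposition 1.1]{JL26b}).

\subsection{Tail asymptotics at every length}

For $\alpha\in(0,2]$, let $G_\alpha$ be the distribution function of the stable law such that, for $\theta>0$,
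\begin{equation}\label{stable}
\log\int e^{-\theta x}\,dG_\alpha(x)=\begin{cases}-\theta^\alpha&\text{if }\alpha<1,\\ \theta\log\theta&\text{if }\alpha=1,\\ \theta^\alpha&\text{if }\alpha>1.\end{cases}
\end{equation}
In particular $G_2$ is Gaussian. From now on $Z$ stands for any one of the processes $W$, $W^*$, $\hat W^*$.

\begin{theorem}\label{main}
There is a constant $C_Z\in(0,\infty)$ such that
\[
\lim_{u\to\infty}\ \sup_{2\le n\le\infty}\big|u^p\,\P(Z_n>u)-C_Z\,\Phi(n,\log u)\big|=0 .
\]
The profile $\Phi$ is the same for the three processes, and $\Phi(\infty,t)=1$.
\begin{itemize}
\item[(i)] If $\kappa=0$, then $\displaystyle\Phi(n,t)=\exp\Big(-\frac{4t}{d\log n}\Big)$.
\item[(ii)] If $\kappa>0$, then $\displaystyle\Phi(n,t)=G_{\kappa\wedge2}\Big(\frac{n-m(t)}{\sigma(t)}\Big)$, where for some constants $\fa,\fb\in(0,\infty)$
\[
\begin{array}{c|ccccc}
&0<\kappa<1&\kappa=1&1<\kappa<2&\kappa=2&\kappa>2\\ \hline
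m(t)&0&\fb t^2\psi(\frac1{\fb t})\sim\fb t\log t&\fa t&\fa t&\fa t\\
\sigma(t)&(\fb t)^{1/\kappa}&\fb t&(\fb t)^{1/\kappa}&\sqrt{\fb t\log t}&\sqrt{\fb t}
\end{array}
\]
\end{itemize}
\end{theorem}

The case $n=\infty$ contains Theorem~\ref{thA}(ii). At $\beta_c$, the theorem gives
\[
\P(W_n>n^x)\sim C_W\,e^{-4x/d}\,n^{-(1+\frac2d)x}\qquad\text{for every }x>0 .
\]

\begin{rem}
The error is $o(u^{-p})$, so the theorem gives no equivalent for lengths so short that $\Phi\to0$. The constants $C_Z,\fa,\fb$ are not explicit. Unlike \cite{JL24a}, we treat only the simple random walk, and we assume exponential moments of negative order. The latter assumption serves only to quote Theorem~\ref{thB}.
\end{rem}

\subsection{Geometric lengths and the Lyapunov exponent}

Theorem~\ref{main} follows from two results. The first says that stopping the polymer at an independent geometric time shifts the tail exponent and leaves the prefactor almost unchanged. For $s\ge0$, let $\cT_s$ be independent of $\omega$ with $\P(\cT_s\ge n)=e^{-sn}$, so that $\cT_0=\infty$.

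\begin{proposition}\label{geom}
There is $c_Z\in(0,\infty)$ such that
\[
\E\big[(Z_{\cT_s}/u-1)_+\big]=(c_Z+o(1))\,u^{-p-\psi(s)}
\]
as $u\to\infty$ and $s\to0$. No relation between $u$ and $s$ is required, and $s=0$ is allowed.
\end{proposition}

The second result describes the shift.

\begin{theorem}\label{lyap}
There are $\fa,\fb\in(0,\infty)$ such that, as $s\downarrow0$,
\[
\psi(s)=\begin{cases}
(4+o(1))/(d\log(1/s))&\text{if }\kappa=0,\\
(\fb+o(1))s^\kappa&\text{if }0<\kappa<1,\\
(\fb+o(1))s\log(1/s)&\text{if }\kappa=1,\\
\fa s-(\fb+o(1))s^{\kappa\wedge2}&\text{if }\kappa>1,\ \kappa\ne2,\\
\fa s-(2\fb+o(1))s^2\log(1/s)&\text{if }\kappa=2.
\end{cases}
\]
If $\kappa=1$, we also have $\psi(\theta s)-\theta\psi(s)=-\fb s\,\theta\log\theta+o(s)$ for every $\theta>0$.
\end{theorem}

\subsection{Consequences of the main results}

Let $\tau_u=\inf\{n:W_n\ge u\}$.

\begin{cor}\label{cortime}
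As $u\to\infty$, we have $\P(\tau_u\le n\mid\tau_u<\infty)=\Phi(n,\log u)+o(1)$ uniformly in $n\ge2$. In particular, if $\kappa=0$, then $\P(\tau_u\le u^y\mid\tau_u<\infty)\to e^{-4/(dy)}$ for all $y>0$.
\end{cor}

\begin{cor}\label{cormom}
As $n\to\infty$,
\[
\E[W_n^p]\sim\frac{p\,C_W}{\Gamma(1+(\kappa\wedge1))\,\psi(1/n)}.
\]
If $\kappa=0$, then $\E[W_n^p]\sim\frac{d+2}4C_W\log n$, and $\tf(p+\eps)=\exp\big(-\frac{4+o(1)}{d\eps}\big)$ as $\eps\downarrow0$.
\end{cor}

\begin{rem}
The exponent $\kappa\wedge1$ was predicted in \cite[Conjecture 2.15]{JL24a}. For $\kappa\notin\{0,1\}$, the orders of magnitude of $\E[W_n^p]$ and $\tf(p+\eps)$ were obtained in \cite[Theorems 2.1 and 2.4]{JL26b}. The orders $n/\log n$ for $\kappa=1$ and $\log n$ for $\kappa=0$ are conjectured there, in Remark 2.2 and after Theorem 2.3. Corollary~\ref{cormom} proves both conjectures.
\end{rem}

\subsection{Organization of the paper}

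Section~\ref{sec:tools} introduces ladder epochs and eigenfunctions. Proposition~\ref{geom} is proved in Section~\ref{sec:geom}. Section~\ref{sec:long} estimates the probability of a long wait between ladder epochs, and Section~\ref{sec:lyap} deduces Theorem~\ref{lyap}. Theorem~\ref{main} and the corollaries are proved in Section~\ref{sec:end}.

Several ideas come from earlier work. Localization at passage times and the analogy with a pinning model are from \cite{JL24a}. The renewal-like structure of passage times is a guiding idea of \cite{JL26b}. The recursion in Proposition~\ref{upper} is close in spirit to the one in \cite{JL26a}. Tilting by a homogeneous eigenfunction, built from an eigenmeasure of the adjoint, is classical for products of finite random matrices \cite{K73,GL16}. Lemma~\ref{perturb} uses the two-norm method of Doeblin and Fortet \cite{DF37}. For finite-dimensional recursions, Gaussian limits for conditioned passage times are proved in \cite{BCDZ,MX23}. The other regimes of Theorem~\ref{main} arise because the mass can spread over $\Z^d$ for a long time before it localizes again.

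\subsection{Notation}

For $\nu:\Z^d\to\mathbb R$, we write $|\nu|$ for the pointwise absolute value, $\|\nu\|_a$ for the $\ell^a$ norm, and $\|\nu\|=\|\nu\|_1$. Matrices act on the right. Let $D$ be the transition matrix of the walk and $g_n=\delta_0D^n$. We set
\[
\nu_0=\nu,\qquad \nu_n(x)=\xi_{n,x}\,(\nu_{n-1}D)(x),
\]
and write $\nu_n=\nu A_n$, so that $\hat W_n=\delta_0A_n$. Let $\cM$ be the set of $\mu\in\ell^1_+(\Z^d)$ carried by a single parity class, and let $\bar\mu=\mu/\|\mu\|$. We write $\E_\mu$ for the Markov chain $(\mu_n)$ started from $\mu\in\cM$, and $\|\mu_\infty\|$ for the limit of the martingale $\|\mu_n\|$. Let $\tau_v=\inf\{n\ge0:\|\mu_n\|\ge v\}$. An expectation involving the state $\mu_S$ at a stopping time $S$ is always restricted to $\{S<\infty\}$.

We use three standard facts about $g_n$. First, $\|g_n\|_q^q\sim\gamma_qn^{-d(q-1)/2}$ locally uniformly in $q>1$, with $\gamma_q$ positive and continuous. Second, $\|g_n-g_n(\cdot-x)\|\le C|x|/\sqrt n$ for even $x$. Third, the two-sided Gaussian bounds give $g_n\le Cg_{kn}$ for some fixed odd $k\ge3$.

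A \emph{gauge} is a nonzero, continuous, monotone, sublinear and translation invariant function $N$ on $\ell^1_+$. We extend it to $\ell^1$ by $N(\nu)=N(|\nu|)$. Every gauge satisfies, with $C=C(d)$,
\begin{equation}\label{gauge}
N(\nu D)\le N(\nu),\qquad N(\nu D^n)\le\|\nu\|N(g_n),\qquad N(g_m)\le C\Big(\frac{n+1}{m+1}\Big)^CN(g_n)\quad(m\le n).
\end{equation}

The letters $q,q'$ denote exponents in $[p,\frac32p]$, and \emph{we always write $s=\tf(q)$ and $s'=\tf(q')$}. Constants $c,C$ do not depend on these exponents.

\section{Ladder epochs and eigenfunctions}\label{sec:tools}

\subsection{A configuration which erases the initial condition}

We first show that finitely many weights can force $A_n$ to be almost of rank one, with a large and adjustable gain. Fix positive numbers $\xi_-<1<\xi_+$ in the support of $\xi_{1,0}$.

\begin{lemma}\label{funnel}
There are a probability vector $\phi$ and a summable function $\chi$, both positive on the even sites and zero elsewhere, with the following property. Given $\eps\in(0,1)$ and $B\ge1$, there are $n_1\ge1$, $L\ge1/\eps$, $c>0$ and a finite set $\cB$ of space-time sites such that, for each $y\in[1,B]$, some event $\cE$ satisfies:
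\begin{itemize}
\item[(i)] $\P(\cE)\ge c$, the event $\cE$ depends only on the weights in $\cB$, and on $\cE$ these are at most $2\xi_+$;
\item[(ii)] on $\cE$ there is $\varrho\ge0$ with $\|\varrho\|\le\eps L$ such that, for all $\nu\in\ell^1$ carried by the even sites,
\[
\big|\nu A_{n_1}-yL\langle\nu,\chi\rangle\phi\big|\le\|\nu\|_\infty\,\varrho+|\nu|A^\circ_{n_1}.
\]
\end{itemize}
Here $A^\circ_n$ is obtained from $A_n$ by replacing the weights in $\cB$ by $1$.
\end{lemma}

\begin{proof}
Let $V=\xi_+$ on a box $\Lambda_0$ and $V=\xi_-$ elsewhere. The operator $DV$ is self-adjoint on $\ell^2$ with weight $1/V$. Choose the box so large that its norm $\rho$ exceeds $1$, and let $U=\rho^{-2}(DV)^2$ act on the even sites.

This operator is irreducible and positive semidefinite. It differs in finitely many entries from $(\xi_-/\rho)^2D^2$, which has norm less than $1$ on $\ell^1$ and on $\ell^2$. So $U$ is quasi-compact on both spaces, and $1$ is a simple eigenvalue on $\ell^2$ with a positive eigenvector $\phi$. Since $\phi-(\xi_-/\rho)^2\phi D^2$ has finite support, $\phi$ is summable, and we normalize it. Generalized eigenvectors in $\ell^1$ belong to $\ell^2$. Hence $U^n$ converges exponentially fast, in the operator norm of $\ell^1$, to $U_\infty:\nu\mapsto\langle\nu,\chi\rangle\phi$, where $\chi$ is proportional to $\phi/V$.

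Pick an even site $z\notin\Lambda_0$ such that $\eta=(\xi_+/\xi_--1)\phi(z)\chi(z)$ satisfies $\eta B\|\chi\|\le\eps/4$. Let $J$ multiply the coordinate $z$ by $\xi_+/\xi_-$, so that $U_\infty JU_\infty=(1+\eta)U_\infty$. Fix $I$ with $(1+\eta)^I\ge B$, and let $i\le I$ satisfy $(1+\eta)^i\le y<(1+\eta)^{i+1}$. Then $(U^nJ)^iU^{n(I+1-i)}$ converges to $(1+\eta)^iU_\infty$ exponentially fast in $n$. Set $n_1=2n(I+1)$ and $L=\rho^{n_1}$. This product equals $L^{-1}A_{n_1}$ for a pattern of weights in $\{\xi_-,\xi_+\}$.

Call an even site \emph{near} if it is within $n_1$ steps of $\Lambda_0\cup\{z\}$. Let $\cB$ consist of the space-time sites that can be reached from near sites up to time $n_1$. Let $\cE$ be the event that the weights in $\cB$ are very close to the pattern. There are $O(n^d)$ near sites. So for $n$ large and a small enough tolerance,
\[
\varrho=\sum_{x\text{ near}}\big|\delta_xA_{n_1}-yL\chi(x)\phi\big|+yL\phi\sum_{x\text{ not near}}\chi(x)
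\]
has mass at most $\eps L$ on $\cE$. A path from a site which is not near meets only weights smaller than $1$ in $\cB$. This gives (ii). There are finitely many patterns, which gives (i).
\end{proof}

The matrix $A_n^\circ$ is independent of $\cE$, and it is a conditional expectation of $A_n$. For $\mu\ge0$ carried by the even sites, let $\cE_\mu=\cE\cap\{\max_{n\le n_1}\|\mu A_n^\circ\|\le2\|\mu\|\}$. Doob's inequality gives $\P(\cE_\mu)\ge\P(\cE)/2$. On $\cE_\mu$,
\begin{equation}\label{funnel2}
\big\|\mu_{n_1}-yL\langle\mu,\chi\rangle\phi\big\|\le3\eps L\|\mu\|,\qquad \max_{n\le n_1}\|\mu_n\|\le2(2\xi_+)^{n_1}\|\mu\|.
\end{equation}

\subsection{Ladder epochs}

Fix $1<a<a'<p$, with $a>1+\frac2d$ if $\kappa>0$, and set
\[
\vartheta=\frac d2(a-1),\qquad r=8p\,\frac{a'-1}{a'-a}.
\]
Thus $\vartheta>1$ if $\kappa>0$, and $\vartheta\in(0,1)$ if $\kappa=0$. Given $\delta>0$, we call $\mu\ne0$ \emph{localized} if $\|\mu\|_\infty\ge\delta\|\mu\|$. Let $\cL$ be the set of localized probability vectors in $\cM$. Define
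\[
T=\inf\{n\ge1:\ \|\mu_n\|\ge2\|\mu_0\|\text{ and }\mu_n\text{ is localized}\},\qquad M=\sup_{n\le T}\|\mu_n\|.
\]
The \emph{ladder epochs} $T_1=T,T_2,\dots$ are obtained by iterating this definition, and $T_0=0$. Let
\[
w(\mu)=\E_\mu\big[\|\mu_\infty\|^p;\,T=\infty\big].
\]

\begin{lemma}\label{ladder}
If $\delta$ is small enough, the following hold uniformly over $\|\mu\|=1$.
\begin{itemize}
\item[(i)] $\E_\mu[M^r]\le C$.
\item[(ii)] For each $j$, $\P_\mu(n<T_j<\infty)\to0$ as $n\to\infty$.
\item[(iii)] $\E_\mu[\|\mu_n\|^q;n<T]\to w(\mu)$ as $n\to\infty$ and $q\to p$.
\end{itemize}
\end{lemma}

We fix such a $\delta$, with $\delta\le\|\phi\|_\infty/2$.

\begin{proof}
Let $\Delta_n=\|\mu_n\|-\|\mu_{n-1}\|$. On $\{n\le\tau_2\}$, the Marcinkiewicz--Zygmund inequality gives
\[
\E[|\Delta_n|^{2r}\mid\cF_{n-1}]\le C\|\mu_{n-1}D\|_2^{2r}\le C\,\E[\Delta_n^2\mid\cF_{n-1}].
\]
So the finite number $x_k=\E\sum_{n\le\tau_2\wedge k}|\Delta_n|^{2r}$ satisfies $x_k\le C\,\E\|\mu_{\tau_2\wedge k}\|^2\le C(1+x_k^{1/r})$. Hence $\E_\mu\|\mu_{\tau_2}\|^{2r}\le C$. By Cauchy--Schwarz and Theorem~\ref{thA}(iii), if $\delta$ is small, then $\E_\mu\|\mu_{\tau_2}\|^r\le\frac12$ whenever $\mu$ is not localized.

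Let $\tau^{(j)}$ be the successive doubling times of the mass. If $j\ge1$ and $\tau^{(j)}<T$, the state at time $\tau^{(j)}$ is not localized. By induction, $\E[\|\mu_{\tau^{(j)}}\|^r;\tau^{(j)}\le T]\le C2^{-j}$. Summing over $j$ gives (i).

On $\{n<T_j<\infty\}$ we have $\sup_{k>n}\|\mu_k\|_\infty\ge\delta$. The mean of this supremum is at most $\E\sup_{k>n}\|\hat W_k\|_\infty$, which tends to $0$ by Theorem~\ref{thB}(i) and domination by $W_\infty^*$. This proves (ii). Finally (iii) follows from (i), (ii) and $\E\big|\|\mu_n\|-\|\mu_\infty\|\big|\le\E|W_n-W_\infty|$.
\end{proof}

\subsection{Eigenfunctions}

For a bounded Borel function $f$ on $\cL$, set
\[
K_qf(\mu)=\E_\mu\big[e^{-sT}\|\mu_T\|^qf(\bar\mu_T)\big].
\]
By Lemma~\ref{ladder}, $K_q\to K_p$ in operator norm as $q\downarrow p$. A \emph{mean} is a positive linear functional $\pi$ on these functions with $\pi(1)=1$. Means form a weak-$*$ compact set, satisfy the H\"older and Minkowski inequalities, and commute with uniform limits. We will not need countable additivity. We write $\E_\pi[Y]$ for $\pi$ applied to $\mu\mapsto\E_\mu[Y]$. Let $(\mu\star\nu)(z)=\sum_x\mu(x+z)\nu(x)$.

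\begin{proposition}\label{eigen}
For $q>p$ there is a mean $\pi_q$ with $\pi_qK_q=\pi_q$. Define
\begin{equation}\label{defh}
h_q(\nu)=c_q\sum_{n\ge0}e^{-sn}\,\E_{\pi_q}\big[\|\mu_n\star(\nu D)\|_q^q;\,n<T\big],\qquad\nu\in\ell^1_+,
\end{equation}
where $c_q$ is such that $h_q(\delta_0)=1$. Then $N_q=h_q^{1/q}$ is a gauge, and
\begin{equation}\label{harm}
\|\nu\|_\infty\le N_q(\nu)\le\|\nu\|,\qquad \E[h_q(\nu_1)]=e^sh_q(\nu).
\end{equation}
\end{proposition}

\begin{proof}
For $z>s$, let $K_{q,z}$ be $K_q$ with $s$ replaced by $z$, and let $\Sigma(z)=\sum_{j\ge0}K_{q,z}^j1(\delta_0)$. Cutting at ladder epochs and using Lemma~\ref{ladder}(i), we get
\[
\Sigma(z)\le\sum_ne^{-zn}\E[W_n^q]\le\frac{C}{1-e^{-s}}\,\Sigma(z).
\]
So $\Sigma(z)$ is finite, and it diverges as $z\downarrow s$. Moreover $K_{q,z}\to K_q$ in norm. Any cluster point of the means $f\mapsto\Sigma(z)^{-1}\sum_jK^j_{q,z}f(\delta_0)$ is therefore invariant.

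For a $q$-homogeneous function $F$ which is bounded on probability vectors, let $\Pi(F)=\sum_ne^{-sn}\E_{\pi_q}[F(\mu_n);n<T]$. Shifting $n$ by one and using invariance shows that $\Pi$ takes the value $e^s\Pi(F)$ on the function $\mu\mapsto\E_\mu[F(\mu_1)]$. By translation invariance of the weights,
\[
\E\|\mu\star(\nu_1D)\|_q^q=\sum_z\E\Big[\Big(\sum_x(\mu D)(x+z)\,\xi_{1,x}\,(\nu D)(x)\Big)^q\Big]=\E\|\mu_1\star(\nu D)\|_q^q .
\]
Applying $\Pi$ gives the identity in \eqref{harm}. Here $\Pi$ commutes with the expectation over $\nu_1$, because the integrand depends continuously on $\nu_1\in\ell^1$, uniformly over $\|\mu\|=1$. Minkowski's inequality shows that $N_q$ is a gauge. The two bounds then follow from $N_q(\delta_0)=1$.
\end{proof}

Let $h=h_p$ and $\pi_p$ be cluster points of $h_q$ (pointwise) and $\pi_q$ as $q\downarrow p$. The functions $h_q$ are uniformly Lipschitz on bounded sets of $\ell^1$, so $h$ is a limit along a sequence. Thus $N_p=h^{1/p}$ is a gauge, \eqref{harm} holds for $q=p$, and $\pi_pK_p=\pi_p$.

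Call a stopping time $S$ \emph{tame} if $\E_\mu\sup_{n\le S}\|\mu_n\|^r<\infty$. The ladder epochs are tame. For tame $S$,
\begin{equation}\label{stop}
h_q(\mu)=\E_\mu\big[e^{-sS}h_q(\mu_S)\big].
\end{equation}
For $q>p$ this is optional stopping, and the case $q=p$ follows by dominated convergence. Let $\Q^q_\mu$ be the law with density $e^{-sn}h_q(\mu_n)/h_q(\mu)$ on each $\cF_n$. The chain is Markov under $\Q^q_\mu$, and by \eqref{stop} tame stopping times are $\Q_\mu^q$-a.s.\ finite.

\subsection{Overshoot and tightness}

For $v\ge\|\mu\|$, let $S_v$ be the first epoch $T_j$, $j\ge1$, at which the mass is at least $v$. The mass at least doubles between epochs, so $\sum_j\|\mu_{T_j}\|^{r-q}\ind_{\{\|\mu_{T_j}\|\le v\}}\le2v^{r-q}$. Also $\|\mu_{T_j}\|^q\le\delta^{-q}h_q(\mu_{T_j})$ for $j\ge1$. Using Lemma~\ref{ladder}(i) and then passing to $\Q_\mu^q$, we obtain
\begin{equation}\label{level}
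\E_\mu\Big[\sup_{n\le S_v}e^{-sn}\|\mu_n\|^r\Big]\le C\sum_{j\ge0}\E_\mu\big[e^{-sT_j}\|\mu_{T_j}\|^r;\|\mu_{T_j}\|\le v\big]\le C\|\mu\|^qv^{r-q}.
\end{equation}
In particular, for all $v>0$,
\begin{equation}\label{weak}
\E_\mu[e^{-s\tau_v};\tau_v<\infty]\le C(\|\mu\|/v)^q.
\end{equation}

Let $\out_R(\mu)=\inf_x\bar\mu(\{y:|y-x|_\infty>R\})$. The next lemma says that after many epochs, almost all of the mass sits in a single region of bounded size.

\begin{lemma}\label{tight}
For every $\eps>0$ there are $j$ and $R$ such that $K_q^j\ind_{\{\out_R>\eps\}}\le\eps$ on $\cL$, for all $q$. In particular $\pi_q(\out_R>\eps)\le\eps$.
\end{lemma}

\begin{proof}
Let $R=2t$. Suppose that $T_j\le t$, $\|\mu_{T_j}\|\ge v$ and $\out_R(\mu_{T_j})>\eps$. Then $\mu_{T_j}(x)\ge\delta v$ for some $x$. Moreover $\mu_{T_j}$ gives mass at least $\eps v/(2d)$ to $\{y:(y-x)\cdot e>2t\}$ for one of the $2d$ unit vectors $e$.

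Fix $e$, and let $z$ be the least value of $x\cdot e$ among the sites with $\max_{n\le t}\mu_n(x)\ge\delta v$. The event $\{z=k\}$ depends on the weights in $\{y\cdot e\le k+t\}$. The mass of $\{y\cdot e>k+2t\}$ up to time $t$ depends on the other weights. Summing over $k$ and $e$ and using \eqref{weak} with $q=p$, we find that the event considered has probability at most
\[
2d\,\P_\mu(\tau_{\delta v}<\infty)\,\P_\mu(\tau_{\eps v/(2d)}<\infty)\le C\eps^{-p}v^{-2p}.
\]
A sum over dyadic $v\ge2^j$ now gives
\[
K_q^j\ind_{\{\out_R>\eps\}}(\mu)\le C\eps^{-p}2^{-jp/2}+\E_\mu\big[\|\mu_{T_j}\|^q;T_j>t\big].
\]
Choose $j$ large, and then $t$ large by Lemma~\ref{ladder}.
\end{proof}

\section{Proof of Proposition~\ref{geom}}\label{sec:geom}

\subsection{A ratio limit theorem}

\begin{proposition}\label{ratio}
Given $B_0$ and $\eps>0$, there is $v_0>0$ such that the following holds for every $q$. Let $H:\cM\to[0,\infty)$ be translation invariant, with $H(0)=0$ and
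\begin{gather}
|H(\mu)-H(\nu)|\le B_0\|\mu-\nu\|\,(\|\mu\|+\|\nu\|)^{q-1},\label{lip}\\
H(\mu)=\E_\mu[e^{-sS}H(\mu_S)]\quad\text{for all stopping times }S\le\tau_1.\label{meanv}
\end{gather}
Then the oscillation of $H/h_q$ over localized states of mass at most $v_0$ is at most $\eps$.
\end{proposition}

\begin{proof}
The ratio $\rho=H/h_q$ is bounded on localized states. Let $O(v)$ be its oscillation over those of mass at most $v$, and let $\mu$ be one of them. We may assume that $\eps$ is small. In this proof $C$ does not depend on $\eps$.

By \eqref{level}, there is a constant $L_1$ with $\Q^q_\mu(\|\mu_{S_v}\|\le L_1v)\ge\frac12$. On this event, translate a largest atom of $\mu_{S_v}$ to the origin. Then $\langle\mu_{S_v},\chi\rangle/v$ lies in the fixed interval $[\delta\chi(0),L_1\|\chi\|_\infty]$. Apply Lemma~\ref{funnel} after time $S_v$, with $y=L_1\|\chi\|_\infty v/\langle\mu_{S_v},\chi\rangle$. By \eqref{funnel2}, there are $L',L''$ and $\gamma>0$, independent of $\mu$, $v$ and $q$, such that with $\Q_\mu^q$-probability at least $\gamma$ the chain enters
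\[
\mathcal U=\Big\{\nu:\inf_x\|\nu-L'v\,\phi(\cdot-x)\|\le C\eps L'v\Big\}
\]
before time $S_{L''v}$. The states in $\mathcal U$ are localized, and by \eqref{lip} the oscillation of $\rho$ on $\mathcal U$ is at most $C\eps$.

Let $S$ be the minimum of $S_{L''v}$ and the hitting time of $\mathcal U$. Take $K>L'+L''$ and suppose that $Kv\le1$. Apply \eqref{meanv} at time $S\wedge\tau_{Kv}$, and use \eqref{level} on $\{\tau_{Kv}\le S\}$. This gives
\[
\big|\rho(\mu)-\Q^q_\mu[\rho(\mu_S);S<\tau_{Kv}]\big|+\Q^q_\mu(\tau_{Kv}\le S)\le CL''/K.
\]
Since $\mathcal U$ does not depend on $\mu$, we conclude that
\[
O(v)\le(1-\gamma)O(Kv)+C\gamma\eps+CL''/K .
\]
Choose $K\ge L''/(\gamma\eps)$ and iterate. Then $O(K^{-j})\le C(1-\gamma)^j+C\eps$, which suffices.
\end{proof}

\subsection{Conclusion of the proof}

Define $Z$ for a general initial state as $\|\mu_n\|$, $\sup_{k\le n}\|\mu_k\|$ or $\sup_{k\le n}\|\mu_k\|_\infty$, and let $H_s(\mu)=\E_\mu[(Z_{\cT_s}-1)_+]$. By \eqref{weak}, $H_s(\mu)\le C\|\mu\|^q$. Since $H_s$ is convex and nondecreasing, this implies \eqref{lip}. The mass is below $1$ before $\tau_1$, and $\cT_s$ has no memory, so \eqref{meanv} follows from the Markov property.

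With $s=0$, Proposition~\ref{ratio} gives a constant $c_Z$ such that
\begin{equation}\label{infinite}
\lim_{u\to\infty}u^pH_0(\mu/u)=c_Z\,h(\mu)\qquad\text{uniformly on }\cL .
\end{equation}
It is positive by Theorem~\ref{thA}(ii). For general $s$, the proposition gives $|u^qH_s(\delta_0/u)-K^qH_s(\delta_0/K)|\le\eps$ for all $u\ge K$, once $K$ is large. As $s\to0$, the second term tends to $K^pH_0(\delta_0/K)$, which is within $\eps$ of $c_Z$. Since $q=p+\psi(s)$, Proposition~\ref{geom} follows.\qed

\subsection{Two by-products}

For $\mu\in\cL$, let $\fm(\mu)=\E_\mu[h(\mu_T)\log\|\mu_T\|]$. By \eqref{stop} and Lemma~\ref{ladder}, we have $\delta^p\log2\le\fm\le C$. Set $\Lambda=p(p-1)c_W$.

\begin{lemma}\label{conv}
As $q\downarrow p$, we have $h_q\to h$ pointwise on $\cM$ and uniformly on $\cL$. Moreover $\pi_q(w)/\pi_q(\fm)\to\Lambda=\pi_p(w)/\pi_p(\fm)$. In particular $\pi_q(w)\ge c$ for $q$ close to $p$.
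\end{lemma}

\begin{proof}
Any cluster point of $(h_q)$ satisfies the assumptions of Proposition~\ref{ratio} with $q=p$. By homogeneity it equals $h$ on localized states, and by \eqref{stop} it equals $h$ on $\cM$. This gives pointwise convergence. The convergence is then uniform over probability vectors carried by a box of given size. Now write
\[
h_q-h=(K_q^j-K_p^j)h_q+K_p^j(h_q-h)\quad\text{on }\cL .
\]
Since $K_p^j1\le\delta^{-p}$, Lemma~\ref{tight} gives uniform convergence on $\cL$.

Every cluster point of $(\pi_q)$ is $K_p$-invariant. So it remains to show that $\pi(w)=\Lambda\pi(\fm)$ for every $K_p$-invariant mean $\pi$. For $1<z<p$ and $Z=W$, let
\[
V_z(\mu)=\E_\mu\|\mu_\infty\|^z=z(z-1)\int_0^\infty H_0(\mu/u)\,u^{z-1}du .
\]
By \eqref{infinite}, $(p-z)V_z\to\Lambda h$ uniformly on $\cL$ as $z\uparrow p$. The Markov property at $T$ and the invariance of $\pi$ give
\[
\E_\pi\big[\|\mu_\infty\|^z;T=\infty\big]=\E_\pi\big[(\|\mu_T\|^p-\|\mu_T\|^z)V_z(\bar\mu_T)\big].
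\]
Let $z\uparrow p$.
\end{proof}

\section{Long waits between ladder epochs}\label{sec:long}

Set $b_q(n)=h_q(g_n)$, which is nonincreasing in $n$. We have
\[
h_q(\mu)\,\Q_\mu^q(T>n)=e^{-sn}\,\E_\mu[h_q(\mu_n);n<T].
\]
In this section we estimate $b_q$, and we compare the last expectation with $w(\mu)b_q(n)$.

\subsection{Smoothing}

\begin{lemma}\label{smooth}
Fix $B\ge1$ and $\eps>0$. Let $n\to\infty$ and $q,q'\to p$. Uniformly over gauges $N$ and $k\ge n/B$,
\begin{equation}\label{sm1}
\E_{\pi_{q'}}\big[N(\mu_nD^k)^q;n<T\big]=(\pi_{q'}(w)+o(1))\,N(g_{n+k})^q .
\end{equation}
Uniformly over gauges $N$ and $k\ge0$,
\begin{equation}\label{sm2}
\E_{\pi_{q'}}\big[N(\mu_nD^k)^q;n<T\big]\ge(\pi_{q'}(w)-o(1))\,N(g_{n+k+\lceil\eps n\rceil})^q .
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\lfloor k/2\rfloor$. By Theorem~\ref{thB}(i), the laws $\hat W_n/W_n$ and $g_n$ can be coupled so that the distance between the two points is $o(\sqrt n)$ in probability. The translation estimate for $g_t$ and the uniform integrability of $(W_n)$ then give $\E\|\hat W_nD^t-W_ng_{n+t}\|\to0$. By linearity and Lemma~\ref{tight}, the variable
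\[
Y=\inf_x\big\|\mu_nD^t-\|\mu_n\|\,g_{n+t}(\cdot-x)\big\|
\]
satisfies $\E_{\pi_{q'}}[Y]\to0$. By \eqref{gauge},
\[
\big|N(\mu_nD^k)-\|\mu_n\|N(g_{n+k})\big|\le Y\,N(g_{k-t})\le C_B\,Y\,N(g_{n+k}).
\]
On $\{n<T\}$ we have $Y\le2M$, so \eqref{sm1} follows from Lemma~\ref{ladder}. To get \eqref{sm2}, apply \eqref{sm1} with $k+\lceil\eps n\rceil$ and use $N(\nu D)\le N(\nu)$.
\end{proof}

\subsection{The eigenfunction at a heat kernel}

For $q>p$, set
\[
\kappa_q=\frac d2(q-1)-1,\qquad \hat c_q=\gamma_q\,c_q\,\pi_q(w),\qquad I_q(k)=\sum_{n\ge0}e^{-sn}(n+k)^{-1-\kappa_q}.
\]

\begin{lemma}\label{bq}
As $k\to\infty$ and $q\downarrow p$, we have $b_q(k)\ge(1-o(1))\hat c_qI_q(k)$. The matching upper bound holds if $\kappa>0$, or if $sk$ stays in a compact subset of $(0,\infty)$. Furthermore:
\begin{itemize}
\item[(i)] if $\kappa>0$, then $k^\kappa b_p(k)$ converges to a limit in $(0,\infty)$;
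\item[(ii)] if $\kappa=0$, then $b_q(k)\le C\hat c_q\,s^{\vartheta-1}(k+1)^{\vartheta-1-\kappa_q}$ for all $k\ge0$ and all $q>p$ close to $p$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{defh}, $b_q(k)=c_q\sum_ne^{-sn}\E_{\pi_q}[\|\mu_nD^{k+1}\|_q^q;n<T]$. Let $\theta=(a-1)/(a'-1)$. On $\{n<T\}$,
\[
\|\mu_nD^{k+1}\|_q^q\le\big(M\|g_{k+1}\|_\infty\big)^{q-a}\|\mu_n\|_a^a\le C(k+1)^{-\frac d2(q-a)}M^{q-a+1-\theta}\big(\|\mu_n\|_{a'}^{a'}\big)^\theta .
\]
Convexity and Theorem~\ref{thB}(ii) give $\E_\mu\|\mu_n\|_{a'}^{a'}\le C(n+1)^{-d(a'-1)/2}$. By H\"older's inequality and the choice of $r$,
\begin{equation}\label{crude}
\E_{\pi_q}\big[\|\mu_nD^{k+1}\|_q^q;n<T\big]\le C(k+1)^{-1-\kappa_q}\Big(\frac{k+1}{n+1}\Big)^\vartheta .
\end{equation}
Summing over $n$ proves (ii). By \eqref{gauge}, the bound \eqref{crude} also holds without its last factor.

We have $I_q(k)\ge ck^{-1-\kappa_q}\min(k,1/s)$, so any fixed number of terms is negligible in both sums. The lower bound thus follows from \eqref{sm2} with $N=\|\cdot\|_q$. For the upper bound, use \eqref{sm1} for $n\le Bk$ and \eqref{crude} for $n>Bk$. Relative to $I_q(k)$, the latter terms contribute $O(B^{1-\vartheta})$ if $\kappa>0$. They contribute $O(e^{-Bsk})$ if $sk$ stays in a compact subset of $(0,\infty)$. Let $B\to\infty$.

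For (i), let $q\downarrow p$ with $k$ large and fixed. Then $\liminf\hat c_q$ and $\limsup\hat c_q$ are both within a factor $1+o_k(1)$ of $b_p(k)/\sum_{n\ge k}n^{-1-\kappa}$. This ratio therefore converges to a positive finite limit.
\end{proof}

\subsection{The upper bound}

An upper bound without smoothing is more delicate, since $h_q$ is sensitive to peaks of $\mu_n$ which carry little mass. We show that if such peaks contribute, then the wait ends soon afterwards. This can happen only at a small proportion of times.

\begin{proposition}\label{upper}
The following hold uniformly over $\|\mu\|=1$.
\begin{itemize}
\item[(i)] $\E_\mu[h_q(\mu_n);n<T]\le C\,b_q(n\wedge\lfloor1/s\rfloor)$ for all $n$ and $q$, with $1/0=\infty$.
\item[(ii)] Fix $\eps\in(0,\frac12]$. If $n\to\infty$ and $q\to p$ with $sn$ bounded, then
\[
\E_\mu[h_q(\mu_n);n<T]\le(w(\mu)+o(1))\,b_q(\lfloor(1-\eps)n\rfloor).
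\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $b=b_q$ and $\Q=\Q^q$, and set
\[
U(n)=\sup_{\|\mu\|=1}h_q(\mu)\Q_\mu(T>n),\qquad R(n)=\max_{k\le n}\frac{U(k)}{b(k)}.
\]
If $T_j>t$, one of the first $j$ waits exceeds $t/j$. All but the first start from localized states. With \eqref{gauge}, this gives for any $\nu\in\cM$
\begin{equation}\label{helper}
h_q(\nu)\Q_\nu(T_j>t)\le Cj\|\nu\|^qU(\lfloor t/j\rfloor)\le Cj^C\|\nu\|^qR(t)b(t).
\end{equation}

\emph{Step 1: choosing a good time.} Take $\eta>0$ much smaller than $\eps$, and $L\ge2$. Let $t=\lceil\eta n\rceil$, $S=T\wedge\tau_L$ and $f(k)=h_q(\mu)\Q_\mu(S>k)$. The function $f$ is nonincreasing and bounded by $U$. So for large $n$ there is $k\in[(1-\frac\eps2)n,n-t]$ with
\begin{equation}\label{pigeon}
f(k)-f(k+t)\le C\frac\eta\eps R(n)b(n).
\end{equation}
The Markov property at $\tau_L$ gives
\begin{equation}\label{trunc}
h_q(\mu)\Q_\mu(T>n)\le f(k)+\E_\mu[M^q;M\ge L]\,U(t)\le f(k)+\frac{C_\eta}LR(n)b(n).
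\end{equation}

\emph{Step 2: the bulk.} Let $\zeta$ be the conditional expectation of $\mu_k$ given the weights at times in $[1,m]\cup(k-m,k]$. It is obtained by letting the last $m$ layers act on $\mu_mD^{k-2m}$. By \eqref{harm} and \eqref{gauge},
\begin{equation}\label{bulk}
e^{-sk}\,\E_\mu[h_q(\zeta);k<S]\le e^{-s(k-m)}\,\E_\mu\big[\|\mu_m\|^q;m<T\big]\,b(k-2m).
\end{equation}
The approximation in Theorem~\ref{thB}(iii) depends on the same weights as $\zeta$. So when $\mu=\delta_0$, the quantity $\E|\mu_k(x)-\zeta(x)|$ is at most twice the error in that theorem. It is also at most $2g_k(x)$. Summing over $x$ and using linearity, we get
\begin{equation}\label{llt}
\lim_{m\to\infty}\limsup_{k\to\infty}\sup_{\|\mu\|=1}\E_\mu\|\mu_k-\zeta\|=0 .
\end{equation}

\emph{Step 3: the peaks.} Let $\nu=(\mu_k-\zeta)_+\le\mu_k$. Let $\nu$ evolve from time $k$ to time $k+t$ in the same environment as $\mu_k$, and use \eqref{harm}. On $\{k<S\le k+t\}$, bound the evolved measure by $\mu_{k+t}$. On $\{S>k+t\}$, its mass stays below $L$. Hence
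\[
e^{-sk}\,\E_\mu[h_q(\nu);k<S]\le f(k)-f(k+t)+\E_\mu\big[h_q(\nu)\Q_\nu(\tau_L>t);\,0<\|\nu\|<L\big].
\]
Apply \eqref{helper} with $j=\lceil\log_2(L/\|\nu\|)\rceil$, for which $\tau_L\le T_j$. Since $j^C\|\nu\|^{q-1}\le C_L$, the last term is at most $C_{\eta,L}R(n)b(n)\,\E_\mu\|\mu_k-\zeta\|$.

\emph{Step 4: conclusion.} Given $\eps'>0$, we have $h_q(\mu_k)\le(1+\eps')h_q(\zeta)+C_{\eps'}h_q(\nu)$. Choose in turn $\eta$ small, $L$ large, $m$ large and $n_0$ large. By \eqref{pigeon}--\eqref{llt} and Step 3, for all $n\ge n_0$ and all $q$,
\begin{multline}\label{recur}
h_q(\mu)\Q_\mu(T>n)\le(1+\eps')e^{-s(1-\eps)n}\,\E_\mu\big[\|\mu_m\|^q;m<T\big]\,b(\lfloor(1-\eps)n\rfloor)\\+\eps'R(n)b(n).
\end{multline}
With $\eps=\eps'=\frac12$, this gives $R(n)\le\max\{R(n_0),C+R(n)/2\}$. Since $U\le1$ and $b(k)\ge\|g_k\|_\infty^q$, the number $R(n_0)$ is bounded uniformly in $q$. Hence $R\le C$, which is (i) for $n\le1/s$.

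For $n>1/s$, take $t=\lfloor1/s\rfloor$ and apply \eqref{helper} to $\nu=\mu_{n-t}$, with $j=1\vee\lceil\log_2(2/\|\nu\|)\rceil$. This bounds the left side of (i) by $Cb(t)\E_\mu[1+M^q]$.

Finally, insert $R\le C$ into \eqref{recur} and use Lemma~\ref{ladder}(iii). This gives (ii) with an extra factor $e^{\eps sn}$. Since $b$ is nonincreasing, we can remove that factor by using smaller and smaller values of $\eps$.
\end{proof}

Suppose that $\kappa>0$. Combining Proposition~\ref{upper}, \eqref{sm2} and Lemma~\ref{bq}(i), we find $c_*>0$ such that
\begin{equation}\label{waits}
\sup_{\|\mu\|=1}\E_\mu[h(\mu_n);n<T]\le\frac C{(n+1)^{\kappa}},\qquad \E_{\pi_{q'}}[h(\mu_n);n<T]=(c_*+o(1))\frac{\pi_{q'}(w)}{n^{\kappa}}.
\end{equation}
The second estimate holds as $n\to\infty$ and $q'\to p$, and $q'=p$ is allowed.

\section{Proving Theorem~\ref{lyap}}\label{sec:lyap}

\subsection{Comparing two exponents, and the case $0<\kappa<1$}

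Let $q'>p$ and $q\ne q'$. Summing the increments of $e^{-s'n}h_q(\mu_n)$ up to time $T$ gives
\[
\E_\mu[e^{-s'T}h_q(\mu_T)]-h_q(\mu)=(e^{s-s'}-1)\sum_{n\ge0}e^{-s'n}\,\E_\mu[h_q(\mu_n);n<T].
\]
Apply $\pi_{q'}$. By invariance, the left side becomes
\[
\E_{\pi_{q'}}\big[e^{-s'T}(\|\mu_T\|^q-\|\mu_T\|^{q'})h_q(\bar\mu_T)\big].
\]
By Lemmas~\ref{ladder} and~\ref{conv}, this is $(q-q')(\pi_{q'}(\fm)+o(1))$ as $q,q'\to p$. Using Lemma~\ref{conv} again,
\begin{equation}\label{master}
\frac{\psi(s')-\psi(s)}{s'-s}=\frac{\Lambda+o(1)}{\pi_{q'}(w)}\sum_{n\ge0}e^{-s'n}\,\E_{\pi_{q'}}[h_q(\mu_n);n<T].
\end{equation}
The error tends to $0$ as $s,s'\to0$, whatever their ratio.

If $\kappa>0$, take $q=p$ and use \eqref{waits}. For $\kappa<1$ we get $\psi(s)\sim\Lambda c_*\Gamma(1-\kappa)s^\kappa$, as required. We also get the preliminary bounds
\begin{equation}\label{prelim}
\psi(s)\le Cs\log(1/s)\quad\text{if }\kappa=1,\qquad\psi(s)\le Cs\quad\text{if }\kappa>1.
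\end{equation}

\subsection{The critical case $\kappa=0$}

Write $k=\kappa_q=\frac d2\psi(s)$. We bound \eqref{master} from below for arbitrary $s'$, and from above for $s'$ close to $s$. The unknown factor $\hat c_q$ will then cancel.

Given $\eps>0$, \eqref{sm2} and Lemma~\ref{bq} provide $n_0$ such that, for $s,s'$ small, the right side of \eqref{master} is at least
\[
(1-\eps)\Lambda\hat c_q\sum_{n\ge n_0}\sum_{m\ge0}e^{-s'n-sm}(n+m)^{-1-k}.
\]
The double sum is at least $e^{-s'n_0}\iint_{\mathbb R_+^2}e^{-s'x-sy}(x+y+n_0)^{-1-k}\,dx\,dy$. This integral diverges as $s,s'\to0$, so it is equivalent to
\[
\iint_{\mathbb R_+^2}\frac{e^{-s'x-sy}}{(x+y)^{1+k}}\,dx\,dy=\Gamma(1-k)\frac{(s')^k-s^k}{k(s'-s)}.
\]
Therefore
\begin{equation}\label{low}
|\psi(s')-\psi(s)|\ge(1-o(1))\,\Lambda\hat c_q\,\frac{|(s')^k-s^k|}k .
\end{equation}

Now let $s'>s$, bound $e^{-s'n}$ by $e^{-sn}$ in \eqref{master}, and use Proposition~\ref{upper} and Lemma~\ref{bq}. For $s$ small, the terms with $sn\in[\eps,1/\eps]$ contribute at most
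\[
(1+C\eps)\Lambda\hat c_q\sum_{n\ge1}e^{-sn}I_q(n)\le(1+C\eps)\Lambda\hat c_q\,\Gamma(1-k)s^{k-1}.
\]
By Proposition~\ref{upper}(i) and Lemma~\ref{bq}(ii), the other terms contribute at most $C(\eps^{\vartheta/2}+e^{-1/\eps})\hat c_qs^{k-1}$. Letting $s'\downarrow s$, we obtain at every point of differentiability
\begin{equation}\label{up}
s\psi'(s)\le(1+o(1))\,\Lambda\hat c_q\,s^k .
\end{equation}

Put $k(\ell)=\frac d2\psi(e^{-\ell})$ and divide \eqref{up} by \eqref{low}. For almost every $\ell$ and all $\ell'\ne\ell$,
\begin{equation}\label{diffineq}
\frac{|k'(\ell)|}{|k(\ell)-k(\ell')|}\le(1+o(1))\frac{k(\ell)}{|1-e^{-k(\ell)(\ell'-\ell)}|}\qquad\text{as }\ell,\ell'\to\infty .
\end{equation}
The next lemma gives $\psi(s)\sim4/(d\log(1/s))$. It is essential that $\ell'$ may lie on either side of $\ell$. The two sides give opposite inequalities, and together they enforce an averaged form of the equation $k''=-kk'$.

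\begin{lemma}
Let $k$ be locally Lipschitz and strictly decreasing to $0$. If \eqref{diffineq} holds, then $k(\ell)\sim2/\ell$.
\end{lemma}

\begin{proof}
Letting $\ell'\to\infty$ shows that $|k'|\le2k^2$ for large $\ell$. Hence $1/k(\ell)=O(\ell)$ and $\int^\infty k=\infty$. Fix a small $\eta>0$. Choose $\ell_0$ so large that the $o(1)$ in \eqref{diffineq} is at most $\eta^2$, and define $\ell_i\uparrow\infty$ by $\int_{\ell_i}^{\ell_{i+1}}k=\eta$. Since $|(\log k)'|\le2k$, the function $k$ varies by a factor $1+O(\eta)$ on each interval. Thus
\[
L_i:=\ell_{i+1}-\ell_i=(1+O(\eta))\,\eta/k(\ell_i).
\]
Let $y_i$ be the average of $|k'|$ on $[\ell_i,\ell_{i+1}]$, and let $\bar y_i$ be its average on $[\ell_{i-1},\ell_{i+1}]$.

For $k|x|\le1$ we have
\[
\frac k{|1-e^{-kx}|}=\frac1{|x|}+\frac k2\operatorname{sgn}(x)+O(k^2|x|).
\]
Integrate \eqref{diffineq} over $[\ell_{i-1},\ell_i]$ with $\ell'=\ell_{i+1}$. Then integrate it over $[\ell_i,\ell_{i+1}]$ with $\ell'=\ell_{i-1}$. We get
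\[
\log\frac{\bar y_i}{y_i}\le\frac\eta2+O(\eta^2),\qquad\log\frac{\bar y_i}{y_{i-1}}\le-\frac\eta2+O(\eta^2).
\]
But $\bar y_i$ is an average of $y_{i-1}$ and $y_i$ with weights $\frac12+O(\eta)$. So both inequalities are equalities up to $O(\eta^2)$, and $y_i/y_{i-1}=1-\eta+O(\eta^2)$. Consequently
\[
\frac{k(\ell_i)^2}2=\int_{\ell_i}^\infty k|k'|=(1+O(\eta))\,\eta\sum_{j\ge i}y_j=(1+O(\eta))\,y_i .
\]
This means that $1/k(\ell_{i+1})-1/k(\ell_i)=(\frac12+O(\eta))L_i$. Sum over $i$ and let $\eta\to0$.
\end{proof}

\subsection{A perturbation bound for $\kappa\ge1$}

In the rest of this section $\Q_\mu=\Q_\mu^p$ and $N=N_p$. If $\kappa>1$, let $\hat s=s$ and fix $\alpha\in(1,\frac54]$ with $\alpha<\kappa$. If $\kappa=1$, let $\hat s=s^{2/3}$ and $\alpha=\frac54$. By \eqref{waits} and \eqref{prelim},
\begin{equation}\label{small}
\psi(s)+\sup_{\mu\in\cL}\Q_\mu\big[(1-e^{-sT})^\alpha\big]^{1/\alpha}\le C\hat s .
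\end{equation}

\begin{lemma}\label{perturb}
For small $s$, we have $\sup_{\cL}|h_q-h|\le C\hat s$.
\end{lemma}

\begin{proof}
Let $f=h_q-h$, $\Omega=\sup_\cL|f|$ and $\theta=1-1/\alpha\le\frac15$. For $\|\nu\|=1$, \eqref{stop} and Cauchy--Schwarz give
\[
h_q(\nu)\le\E_\nu\|\nu_T\|^q\le C\big(\E_\nu\|\nu_T\|^p\big)^{1/2}\le Ch(\nu)^{1/2}.
\]
By scaling, $N_q(\nu)\le CN(\nu)^\theta$ for $\nu\in\cM$ with $\|\nu\|\le1$. So there is a least finite constant $\Omega'$ such that
\[
|f(\mu')-f(z\mu)|\le\Omega'\,h(\mu)\,\Delta^\theta,\qquad\text{where }\Delta=\frac{N(\mu'-z\mu)}{N(\mu)}\le1,
\]
for all $\mu\in\cL$, $0\le\mu'\le\mu$ and $z\in[0,1]$. We will prove that, for every small $\eps$,
\begin{equation}\label{twonorm}
\Omega'\le C(\Omega+\hat s),\qquad\Omega\le C\eps^\theta(\Omega+\Omega')+C_\eps\hat s,
\end{equation}
where $C$ does not depend on $\eps$. These two inequalities imply the lemma.

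\emph{Step 1: a stopping time.} Take $\mu\in\cL$ with a largest atom at $0$, and apply Lemma~\ref{funnel} with $y=1$. Let $S=n_1$ on $\cE_\mu$. Otherwise let $S$ be the first ladder epoch of the chain restarted at time $n_1$. Then $S$ is tame and $\mu_S$ is localized. By \eqref{funnel2}, $\|\bar\mu_S-\phi\|\le C\eps$ on $\cE_\mu$, and
\[
\gamma:=\Q_\mu(\cE_\mu)\ge cL^p\,\P(\cE)=:\gamma_\eps>0 .
\]
Let $Y=e^{-sS}\|\mu_S\|^{q-p}-1$. By \eqref{waits}, $\Q_\mu(S>n)\le C_\eps n^{-\kappa}$. As in \eqref{small}, this gives $\Q_\mu[|Y|^\alpha]^{1/\alpha}\le C_\eps\hat s$. Write $\tilde\nu=\nu_S/\|\mu_S\|$. For $0\le\nu\le\mu$, applying \eqref{stop} to $h_q$ and to $h$ yields
\begin{equation}\label{feq}
\frac{f(\nu)}{h(\mu)}=\Q_\mu\Big[\frac{f(\tilde\nu)+Yh_q(\tilde\nu)}{h(\bar\mu_S)}\Big].
\end{equation}

\emph{Step 2: the first inequality.} Subtract the identities \eqref{feq} for $\nu=\mu'$ and $\nu=z\mu$. Let $\Delta_S=N(\mu'_S-z\mu_S)/N(\mu_S)$. By \eqref{stop} applied to $|\mu'-z\mu|$, we have $\Q_\mu[\Delta_S^p]\le\Delta^p$. By H\"older's inequality, the terms containing $Y$ contribute at most $C\Q_\mu[|Y|\Delta_S^\theta]\le C_\eps\hat s\Delta^\theta$. The terms containing $f$ contribute, outside $\cE_\mu$, at most
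\[
\Omega'(1-\gamma)^{1-\theta/p}\Delta^\theta\le\Omega'(1-\tfrac45\gamma)\Delta^\theta .
\]

On $\cE_\mu$ we compare both $f(\tilde\mu')$ and $f(z\bar\mu_S)$ with $f(z'\bar\mu_S)$, where $z'=\langle\mu',\chi\rangle/\langle\mu,\chi\rangle\in[0,1]$. Since $\|\cdot\|_\infty\le N$, we have $|z-z'|\le C\Delta$. The identity $f(z\nu)=z^pf(\nu)+(z^q-z^p)h_q(\nu)$ then gives
\[
|f(z\bar\mu_S)-f(z'\bar\mu_S)|\le C(\Omega+\hat s)\Delta .
\]
The vector $\nu=\mu'-z'\mu$ satisfies $\langle\nu,\chi\rangle=0$ and $N(\nu)\le C\Delta$. By Lemma~\ref{funnel}(ii), on $\cE$ we have $N(\nu_{n_1})\le\eps LN(\nu)+N(|\nu|A^\circ_{n_1})$. By Jensen's inequality and \eqref{harm}, the last term has $p$-th moment at most $N(\nu)^p$, and it is independent of $\cE$. Since $\eps L\ge1$,
\[
\Q_\mu\Big[\frac{N(\nu_S)^p}{N(\mu_S)^p};\cE_\mu\Big]\le(C\eps L\Delta)^p\,\P(\cE)\le(C\eps\Delta)^p\gamma .
\]
So the difference $f(\tilde\mu')-f(z'\bar\mu_S)$ contributes at most $C\gamma\eps^\theta\Omega'\Delta^\theta$. For one fixed small $\eps$, these bounds add up to $\Omega'\le(1-\gamma_\eps/2)\Omega'+C_\eps(\Omega+\hat s)$. This is the first inequality in \eqref{twonorm}.

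\emph{Step 3: the second inequality.} Let $F=f/h-f(\phi)/h(\phi)$ on $\cL$. Taking $\nu=\mu$ in \eqref{feq} gives $|F(\mu)-\Q_\mu[F(\bar\mu_S)]|\le C_\eps\hat s$. On $\cE_\mu$, compare both $\bar\mu_S$ and $\phi$ with $\bar\mu_S\wedge\phi$. This gives $|F(\bar\mu_S)|\le C\eps^\theta(\Omega+\Omega')$. Since $\gamma\ge\gamma_\eps$,
\[
\sup|F|\le(1-\gamma_\eps)\sup|F|+C\gamma_\eps\eps^\theta(\Omega+\Omega')+C_\eps\hat s .
\]
Finally $\Omega\le2\sup|F|$, because $f(\delta_0)=0$ and $h\le1$ on $\cL$.
\end{proof}

\subsection{The case $\kappa\ge1$}

Define $\bQ[\,\cdot\,]=\pi_p\big(\mu\mapsto h(\mu)\Q_\mu[\,\cdot\,]\big)/\pi_p(h)$. Since $\pi_pK_p=\pi_p$, the sequence $(\bar\mu_{T_j})$ is stationary under $\bQ$. By \eqref{waits}, the tail of $T$ under $\Q_\mu$ is $O(n^{-\kappa})$ uniformly on $\cL$. So $T$ has a proper law under $\bQ$, and $n^\kappa\bQ(T>n)$ has a positive limit. The variable $\log\|\mu_T\|$ has an exponential moment under $\Q_\mu$, uniformly on $\cL$.

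Let $\rho=h_q/h$ and
\[
\Xi=\psi(s)\log\|\mu_T\|+\log\rho(\bar\mu_T)-\log\rho(\mu_0),\qquad Y=\Xi-sT .
\]
Then \eqref{stop} reads $\Q_\mu[e^Y]=1$. By stationarity, $\bQ[\Xi]=\psi(s)\,\bQ[\log\|\mu_T\|]$. By Lemma~\ref{perturb}, $|\Xi|\le C\hat s\log\|\mu_T\|$. Now expand
\[
e^Y=e^{-sT}+\Xi-(1-e^{-sT})\Xi+O(\Xi^2e^{|\Xi|}).
\]
Using \eqref{small} and H\"older's inequality for the third term, we obtain
\[
\psi(s)\,\bQ[\log\|\mu_T\|]=s\int_0^\infty e^{-sx}\,\bQ(T>x)\,dx+O(\hat s^2).
\]
For $1\le\kappa\le2$, the assertions of Theorem~\ref{lyap} follow by inserting the tail of $T$. When $\kappa>1$ we have $\fa=\bQ[T]/\bQ[\log\|\mu_T\|]$. When $\kappa=1$ the error is $O(s^{4/3})$, and the last assertion comes from $\int_0^\infty(e^{-\theta x}-e^{-x})x^{-1}dx=-\log\theta$.

If $\kappa>2$, then $T$ has a moment of order larger than $2$. We may expand further and get $\Q_\mu[Y]=-\frac12\Q_\mu[Y^2]+o(s^2)=O(s^2)$, uniformly on $\cL$. Hence
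\[
(\psi(s)-\fa s)\,\bQ[\log\|\mu_T\|]=-\tfrac12\bQ[Y^2]+o(s^2).
\]
It remains to show that $s^{-2}\bQ[Y^2]$ has a positive limit. Let $Y_i$ be the analogue of $Y$ between $T_{i-1}$ and $T_i$. For $i<i'$, the Markov property gives $\bQ[Y_iY_{i'}]=O(s^3)$. The terms containing $\rho$ telescope, so
\[
s^{-1}\sum_{i\le j}Y_i=(\fa+O(s))\log\|\mu_{T_j}\|-T_j+O(1),
\]
with constants independent of $j$. Thus every cluster value $\varsigma^2$ of $s^{-2}\bQ[Y^2]$ satisfies
\[
\Big|\varsigma\sqrt j-\bQ\big[(\fa\log\|\mu_{T_j}\|-T_j)^2\big]^{1/2}\Big|\le C\qquad\text{for all }j,
\]
which determines $\varsigma\ge0$. Finally, $|Y|/s\ge T-C\log\|\mu_T\|$. The right side exceeds $1$ with positive $\bQ$-probability, since $T$ has a power tail and $\log\|\mu_T\|$ has an exponential moment. So $\varsigma>0$, and Theorem~\ref{lyap} is proved.\qed

\section{Proof of Theorem~\ref{main} and of the corollaries}\label{sec:end}

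\subsection{Proof of Theorem~\ref{main}}

Let $\Psi_n(u)=\E[(Z_n/u-1)_+]$. It is nondecreasing in $n$, by Jensen's inequality when $Z=W$, and it tends to $\Psi_\infty(u)$. So $n\mapsto\Psi_n(u)/\Psi_\infty(u)$ is the distribution function of an integer-valued variable $\cN_u$. Fix $x>0$ and write $t=\log u$. Proposition~\ref{geom} gives
\begin{equation}\label{laplace}
\E\big[e^{-s\cN_{xu}}\big]=\frac{\E[\Psi_{\cT_s}(xu)]}{\Psi_\infty(xu)}=(1+o(1))\,e^{-t\psi(s)}\qquad\text{as }u\to\infty,\ s\to0 .
\end{equation}

If $\kappa=0$, take $s=e^{-yt}$ with $y>0$. By Theorem~\ref{lyap}, the right side tends to $e^{-4/(dy)}$. The function $z\mapsto\exp(-e^{t(z-y)})$ tends to $\ind_{\{z<y\}}$, uniformly away from $z=y$. Hence $\P(\log\cN_{xu}\le yt)\to e^{-4/(dy)}$.

If $\kappa>0$, take $s=\theta/\sigma(t)$ with $\theta>0$. By Theorem~\ref{lyap}, $\theta m(t)/\sigma(t)-t\psi(\theta/\sigma(t))$ tends to the right side of \eqref{stable} with $\alpha=\kappa\wedge2$. So the Laplace transform of $(\cN_{xu}-m(t))/\sigma(t)$ converges on $(0,\infty)$ to that of $G_{\kappa\wedge2}$. After tilting the laws by $e^{-z}$, the transforms converge near $0$, so the tilted laws converge weakly. The original laws then converge vaguely to $G_{\kappa\wedge2}$, and hence weakly.

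In all cases the limiting distribution function is continuous, so the convergence is uniform. Therefore, for each $x>0$ and uniformly in $2\le n\le\infty$,
\[
u^{p-1}\,\E[(Z_n-xu)_+]=c_Z\,x^{1-p}\,\Phi(n,\log u)+o(1).
\]
The left side is convex in $x$. Its one-sided derivatives at $x=1$ are $-u^p\P(Z_n>u)$ and $-u^p\P(Z_n\ge u)$. Bound them by difference quotients and then let the increment tend to $0$. This proves the theorem with $C_Z=(p-1)c_Z$, for both strict and weak inequalities.\qed

\subsection{Proof of Corollaries~\ref{cortime} and~\ref{cormom}}

Corollary~\ref{cortime} follows from $\{\tau_u\le n\}=\{W_n^*\ge u\}$ and $\{W^*_\infty>u\}\subset\{\tau_u<\infty\}\subset\{W^*_\infty\ge u\}$.

For Corollary~\ref{cormom}, Proposition~\ref{geom} gives
\[
\E[W_{\cT_s}^p]=p(p-1)\int_0^\infty\E\big[(W_{\cT_s}/u-1)_+\big]u^{p-1}du\sim\frac{p\,C_W}{\psi(s)}\qquad\text{as }s\downarrow0 .
\]
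The left side is the Laplace--Stieltjes transform of the nondecreasing sequence $\E[W_n^p]$. By Theorem~\ref{lyap}, $\psi$ is regularly varying at $0$ with index $\kappa\wedge1$. Karamata's Tauberian theorem \cite[Theorem 1.7.1]{BGT} gives the equivalent of $\E[W_n^p]$. The statements for $\kappa=0$ follow from $p=1+\frac2d$ and $\psi(s)\sim4/(d\log(1/s))$.\qed

\end{document}
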